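\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\bbd}{\bar{\partial}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ox}{\otimes}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\SL}{\mathcal{L}}
\newcommand{\SN}{\mathcal{N}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SV}{\mathcal{V}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
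\newtheorem{remark}[proposition]{Remark}

\begin{document}

\centerline{\Large\bf THE MIYAOKA--YAU INEQUALITY AND}
\bigskip
\centerline{\Large\bf THE BARTH--LARSEN THEOREM FOR}
\bigskip
\centerline{\Large\bf ASYMPTOTICALLY HOLOMORPHIC SUBMANIFOLDS.}

\vskip 1.2cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\sc Abstract}
{\small We study sequences of asymptotically holomorphic submanifolds of a
closed symplectic manifold, assuming bounded geometry and positivity of the
normal bundle, but no defining equations. We prove that their members
eventually satisfy the Miyaoka--Yau inequality, with no error term, and that
equality forces them to be ball quotients. In real dimension four this is the
symplectic Bogomolov--Miyaoka--Yau conjecture for this class of manifolds,
which realizes every finitely presented fundamental group. We also prove that
they satisfy the Barth--Larsen theorem in the same range as in projective
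space, whatever the ambient manifold is. Determinantal submanifolds show that
the range cannot be enlarged in general.}

\section{Introduction and statement of the main results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$.
We fix a compatible almost complex structure $J$, with metric $g$, and put
$g_k=kg$. When $[\omega/2\pi]$ is the Chern class of a line bundle $L$,
S. Donaldson \cite{Do96} obtained symplectic hypersurfaces of $M$ from
sections of $L^{\ox k}$. D. Auroux \cite{Au97} treated sections of
$E\ox L^{\ox k}$, and V. Mu\~noz, F. Presas and I. Sols \cite{MPS} treated
degeneracy loci. The last authors proposed to develop a projective geometry
for such submanifolds, and compared Chern numbers in order to see how much new
topology each construction brings.

In those works the topology is read from the equations. Our purpose is to find
restrictions which hold independently of the construction. So we keep only the
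estimates that the constructions have in common. A sequence of tensors is
called {\it bounded} if each of its covariant derivatives, including the one
of order zero, has a uniform bound independent of $k$.

\begin{definition} \label{def:ah}
A sequence of closed non-empty submanifolds $Z_k\subset M$ of dimension $2d$,
$0<d<n$, is uniformly asymptotically holomorphic if, for the metrics $g_k$:
\begin{enumerate}
\item The angle between $TZ_k$ and $J\,TZ_k$ tends uniformly to zero.
\item The normal injectivity radius of $Z_k$ is at least a fixed $r_0\in(0,1]$.
\item The second fundamental forms are bounded.
\end{enumerate}
\end{definition}

Choose points $x_k\in Z_k$ and unitary frames of $T_{x_k}M$. In the associated
$g_k$-normal coordinates a subsequence of $Z_k$ converges, smoothly on compact
sets, to a closed complex submanifold $X\subset\C^n$. We call $X$ a {\it
limit} of the sequence. Passing to a further subsequence, bounded tensors
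converge too.

\begin{definition} \label{def:pos}
The sequence has positive normal bundle if there are $\delta>0$ and bounded
metrics $h_k$ on the normal bundles, uniformly equivalent to the induced ones,
such that on every limit $X$ the limit metric $h$ is hermitian and has
Griffiths curvature at least $\delta$.
\end{definition}

The zero sets of \cite{Do96,Au97} and the smooth determinantal submanifolds of
\cite{MPS} are of this kind (Proposition \ref{examples}). Our first result
concerns Chern numbers.

\begin{theorem} \label{my0}
Let $Z_k$ be a uniformly asymptotically holomorphic sequence with positive
normal bundle and $d\geq2$. For $k$ large enough, every component of $Z_k$
verifies
\begin{equation} \label{my}
\big(2(d+1)c_2-d\,c_1^2\big)\,(-c_1)^{d-2}\geq0 .
\end{equation}
In particular $c_1^2\leq3c_2$ if $d=2$. A component for which equality holds
is symplectically deformation equivalent to a compact quotient of the complex
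ball.
\end{theorem}

For canonically polarized complex manifolds \eqref{my} is due to Yau
\cite{Ya77} and, for surfaces, to Miyaoka \cite{Miy77}. The inequality
$c_1^2\leq3c_2$ is conjectured for all symplectic $4$-manifolds of
non-negative Kodaira dimension; see \cite{FL24} for a program towards it and
\cite{JP26} for a recent discussion. C. LeBrun \cite{Le95} proved it in the
presence of an Einstein metric. We do not prove the general conjecture. Theorem
\ref{my0} says that no counterexample can be produced with the estimates and
the positivity which Donaldson's method provides.

The ambient manifold plays a small role here, and we shall prove an intrinsic
statement.

\begin{definition} \label{def:ak}
A sequence $(Z_k,\omega_k,J_k)$ of closed connected symplectic $2d$-manifolds
with compatible almost complex structures is asymptotically K\"ahler if, for
the associated metrics:
\begin{enumerate}
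\item The injectivity radii are bounded below, and the curvature tensors and
the tensors $J_k$ are bounded.
\item $\sup|\nabla J_k|\to0$.
\item $\vol B(x,r)\leq C(1+r)^p$, with $C$ and $p$ independent of $x,r,k$.
\end{enumerate}
The pointed Cheeger--Gromov limits are then complete K\"ahler manifolds
$(X,\omega_X)$. The sequence is canonically positive if there are $\delta>0$
and bounded functions $f_k$ such that $-\rho_X+i\bd\bbd f\geq\delta\omega_X$
on every limit, where $\rho_X$ is the Ricci form and $f$ is the limit of $f_k$.
\end{definition}

\begin{theorem} \label{my1}
The conclusions of Theorem \ref{my0} hold for every canonically positive,
asymptotically K\"ahler sequence with $d\geq2$.
\end{theorem}

No bound on the volume is assumed, and the $Z_k$ need not carry any K\"ahler
structure. Positivity cannot be omitted, since rescaling any fixed almost
K\"ahler manifold gives an asymptotically K\"ahler sequence. The main
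difficulty is that a passage to the limit proves \eqref{my} only up to an
error $o(\vol Z_k)$. We remove this error by separating the region where $Z_k$
is nearly complex hyperbolic from the rest. In the first region the relevant
deformation equations are coercive. In the second one we add a penalization
term to the equations. The remaining error is then proportional to the volume
of the second region, where the Chern--Weil integrand is bounded away from zero.

Our second result is the analogue of the theorem of Barth and Larsen
\cite{Ba70,La73}.

\begin{theorem} \label{barth}
Let $Z_k$ be a uniformly asymptotically holomorphic sequence with positive
normal bundle. For $k$ large enough the pair $(M,Z_k)$ is
$(2d-n+1)$-connected.
\end{theorem}

The closest complex result is Sommese's theorem \cite{So82}, which gives this
range for submanifolds of abelian varieties with ample normal bundle. We use
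Morse theory on a space of paths, as Schoen and Wolfson \cite{SW98} do under
positivity assumptions on the ambient curvature. Here $M$ is arbitrary, and
the positivity has to be brought in by modifying the energy functional. As a
consequence, for $n\geq6$ all these submanifolds of complex codimension two
are zero sets of sections of rank two bundles.

The paper is arranged in the following way. In Section \ref{limits} we
transplant K\"ahler--Einstein metrics from the limits and prove an implicit
function theorem with constants independent of the volume. Section
\ref{sect_my} contains the proofs of Theorems \ref{my0} and \ref{my1}, and
Section \ref{sect_barth} that of Theorem \ref{barth}. In Section
\ref{determinantal} we apply the results to determinantal submanifolds.

\section{Asymptotically K\"ahler sequences} \label{limits}

The letters $c,C$ denote positive constants independent of $k$ and of the
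point. For tensors, $o(1)$ means uniform convergence to zero together with
every covariant derivative. By compactness, a bounded sequence of tensors is
$o(1)$ if and only if it vanishes on every limit. We use this repeatedly to
transfer identities of K\"ahler geometry to $Z_k$. The use of such limits
comes from \cite{Do96}; see also \cite{Mo22}.

\subsection{Submanifolds as asymptotically K\"ahler manifolds}
The following Lemma reduces Theorem \ref{my0} to Theorem \ref{my1}.

\begin{lemma} \label{reduction}
Let $Z_k$ be uniformly asymptotically holomorphic with positive normal bundle.
Any choice of components of $Z_k$, with the forms $k\omega$, is canonically
positive and asymptotically K\"ahler, once finitely many $k$ are discarded.
\end{lemma}

{\bf Proof.}
For $k$ large the restriction of $k\omega$ is symplectic, and its polar
decomposition with respect to $g_k$ gives a compatible $J_k$. These structures
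converge to the K\"ahler structures of the limits $X\subset\C^n$. This gives
conditions 1 and 2 of Definition \ref{def:ak}. Take an intrinsic ball of
radius $r$ and volume $v$. The normal tube of radius $r_0/2$ over it is
embedded and has volume at least $cv$. It lies in an ambient ball of radius
$r+r_0$, whose volume is at most $C(1+r)^{2n}$. This is condition 3.

The adjunction isomorphism $K_X\cong\det N_X$ is an isometry for the euclidean
metrics. Put $f_k=-\frac12\log\det_{\mathbb R}(h_k/g_k)$. Then
$-\rho_X+i\bd\bbd f$ is the curvature form of $\det h$, which is at least
$c\,\omega_X$.
\hfill $\Box$

\medskip
Until the end of Section \ref{sect_my} we fix a sequence as in Theorem \ref{my1}.

\subsection{Approximate K\"ahler--Einstein metrics}
We recall the theorem of Cheng and Yau \cite{CY80}. Let $(X,\theta)$ be a
complete K\"ahler manifold of bounded geometry, and let $F$ be bounded with
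all its derivatives. Then
$$
(\theta+i\bd\bbd u)^d=e^{u+F}\theta^d
$$
has a solution $u$, bounded with all its derivatives, such that
$\theta+i\bd\bbd u$ is uniformly equivalent to $\theta$. The bounds depend
only on those of the data. Moreover a complex manifold has at most one
complete K\"ahler metric with $\Ric=-g$.

On a limit $X$ we apply this to $\theta=-\rho_X+i\bd\bbd f$ and
$F=f+\log(\omega_X^d/\theta^d)$. We obtain a complete K\"ahler metric
$\hat g_X$ with $\Ric=-\hat g_X$, with the same bounds for all the limits.

\begin{proposition} \label{ke}
There are bounded $J_k$-hermitian metrics $\hat g_k$ on $Z_k$, uniformly
equivalent to the given ones, which converge to $\hat g_X$ on every limit $X$.
\end{proposition}

{\bf Proof.}
Fix an integer $R$. For $k$ large, every ball $B(x,R)\subset Z_k$ has an
embedding $\psi_x$ in some limit which preserves the metric and the almost
complex structure up to an error $1/R$ in $C^R$-norm. Otherwise the centres of
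the exceptional balls would give a pointed sequence with no convergent
subsequence. So we may take $R=R_k\to\infty$.

Choose a net in $Z_k$ and a bounded partition of unity subordinate to the unit
balls centred at its points, with uniformly bounded multiplicity. Use it to
average the metrics $\psi_x^*\hat g_X$, and let $\hat g_k$ be the
$J_k$-invariant part of the result. The required bounds are clear.

Suppose that $(Z_k,x_k)$ converges to $Y$ along a subsequence, and let $y_k$
be points of the nets at bounded distance from $x_k$. The metrics pulled back
by $\psi_{y_k}$ are defined on balls exhausting $Y$. Any limit of them is a
complete K\"ahler metric on $Y$ with $\Ric=-g$, and so equals $\hat g_Y$.
Hence all the terms of the average converge to $\hat g_Y$.
\hfill $\Box$

\medskip
{}From now on norms are taken with $\hat g_k$, and $\|\cdot\|$ is the
$L^2$-norm. The polynomial growth condition still holds.

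\subsection{A uniform implicit function theorem}
Weighted $L^2$ estimates have been used to perturb almost Einstein metrics
without a volume bound in \cite{HJ22}; compare \cite{FP20}. Under polynomial
growth the argument is short.

\begin{lemma} \label{ift}
Let $P_k$ be formally self-adjoint operators on tensor bundles over $Z_k$, with
principal part $\frac12\nabla^*\nabla$ and bounded coefficients, such that
$\la P_k\alpha,\alpha\ra\geq c\|\alpha\|^2$. Let $\Phi_k$ be nonlinear second
order operators, whose defining functions are bounded with all their
derivatives on a fixed neighborhood of the zero jet. Suppose that
$\Phi_k(0)=o(1)$ and that the coefficients of $D\Phi_k(0)-P_k$ are $o(1)$. Then
for $k$ large there are smooth solutions of $\Phi_k(\alpha_k)=0$ with
$\alpha_k=o(1)$.
\end{lemma}

{\bf Proof.}
Fix $x\in Z_k$ and put $w=\exp(-\sqrt c\,\dist(x,\cdot))$. Integration by
parts gives
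$$
\re\la P_k\alpha,w^2\alpha\ra=\la P_k(w\alpha),w\alpha\ra
-\frac12\int|dw|^2|\alpha|^2\geq\frac c2\|w\alpha\|^2 .
$$
So $\|w\alpha\|\leq C\|wP_k\alpha\|$. Polynomial growth gives $\|w\|\leq C$,
and therefore the $L^2$-norm of $\alpha$ on $B(x,1)$ is at most
$C\sup|P_k\alpha|$. By the interior Schauder estimates the invertible operator
$P_k:C^{r+2,1/2}\to C^{r,1/2}$ has inverse bounded independently of $k$, for
each $r$. The same then holds for $D\Phi_k(0)$. The quadratic remainder of
$\Phi_k$ is uniformly estimated in these norms, so the contraction principle
gives a solution tending to zero in $C^{r+2,1/2}$. It is unique in a fixed
small ball of $C^{2,1/2}$, hence independent of $r$, and it is smooth by
elliptic regularity.
\hfill $\Box$

\section{The Miyaoka--Yau inequality} \label{sect_my}

\subsection{Proof of the main result}
For an almost hermitian structure, denote by $R_0$ the algebraic curvature
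tensor of constant holomorphic sectional curvature with $\Ric=-g$. We put
$$
b_k=|\Rm(\hat g_k)-R_0|,\qquad v_k=\vol\{b_k>a\},
$$
where $a>0$ is a small number depending only on $d$. Let $\chi_k$ be the
composition of $b_k^2$ with a fixed smooth function with values in $[0,1]$,
chosen so that $\chi_k=0$ where $b_k\leq a$ and $\chi_k=1$ where $b_k\geq2a$.
This is a bounded sequence. We write $\e_k$ for various sequences of positive
numbers tending to zero. The basic observation is that
\begin{equation} \label{support}
\alpha_k=o(1)\quad\Longrightarrow\quad
\|\chi_k\alpha_k\|^2_{H^r}+\int\chi_k|\alpha_k|^2\leq\e_kv_k
\end{equation}
for each fixed $r$. We shall use two results, to be proved in the next
Subsections.

\begin{proposition} \label{key4}
If $d=2$, there are riemannian metrics $g'_k=\hat g_k+o(1)$ such that
$\|\Ric(g'_k)+g'_k\|^2\leq\e_kv_k$ for $k$ large.
\end{proposition}

\begin{proposition} \label{key6}
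If $d\geq3$, there are almost complex structures $J'_k=J_k+o(1)$ whose
Nijenhuis tensors verify $\|N_k\|^2_{H^3}\leq\e_kv_k$ for $k$ large.
\end{proposition}

{\bf Proof of Theorem \ref{my1} for $d=2$.}
The Chern--Ricci form of $(\hat g_k,J_k)$ is $-\hat\omega_k+o(1)$, where
$\hat\omega_k$ is the fundamental form. Hence $c_1^2>0$ and
$c_1\cdot[\omega_k]<0$ for $k$ large. On a closed symplectic $4$-manifold with
these properties, Taubes' theorem \cite{Ta94} gives solutions of the
Seiberg--Witten equations for every metric. (For $b^+=1$ the two inequalities
place every metric in Taubes' chamber.) By \cite{Le95,Le97} the scalar
curvature of every metric then verifies $\int s^2\geq32\pi^2c_1^2$, with
equality only for K\"ahler metrics.

Let $e$ and $\tau$ be the Euler characteristic and the signature. We have
$c_2=e$, $c_1^2=2e+3\tau$ and
$$
2e-3\tau=\frac1{4\pi^2}\int\Big(\frac{s^2}{24}+2|W_-|^2-\frac12|\Ric_0|^2\Big),
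$$
where $\Ric_0$ is the trace-free Ricci tensor. Therefore
\begin{equation} \label{gb}
\frac43(3c_2-c_1^2)=\frac1{96\pi^2}\Big(\int s^2-32\pi^2c_1^2\Big)
+\frac1{4\pi^2}\int\Big(2|W_-|^2-\frac12|\Ric_0|^2\Big).
\end{equation}
We evaluate this at $g'_k$. On a K\"ahler--Einstein surface with $\Ric=-g$ the
tensor $\Rm-R_0$ is $W_-$. So $|W_-(g_k')|\geq ca$ on $\{b_k>a\}$ for $k$
large. By Proposition \ref{key4} the last integral in \eqref{gb} is at least
$$
\int|W_-|^2+(ca^2-\e_k)v_k\geq0 .
$$
This proves the inequality.

If equality holds, then $v_k=0$, $W_-=0$ and $\int s^2=32\pi^2c_1^2$. So $g'_k$
is Einstein, K\"ahler and self-dual, that is, complex hyperbolic. Its K\"ahler
form spans the simple eigenspace of $W_+$, so up to sign it is uniformly close
to $\hat\omega_k$. With the right sign, $\omega_k$ tames the complex structure,
and the segment from $\omega_k$ to the K\"ahler form consists of symplectic
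forms.
\hfill $\Box$

\medskip
{\bf Proof of Theorem \ref{my1} for $d\geq3$.}
We work with $J'=J_k'$ and omit the index $k$ when possible. A volume form
defines a hermitian metric on the canonical bundle, and so a unitary
connection with $(0,1)$-part $\bbd$. Let $\theta_u$ be the real curvature form
associated to $e^u\vol_{\hat g}$. It is closed, it represents $-2\pi c_1$, and
$\theta_u=\theta_0-\frac12d(du\circ J')$. Consider
$$
\Phi(u)=u-\log\frac{(\theta_u^{1,1})^d}{d!\,\vol_{\hat g}} .
$$
On every limit $\Phi(0)=0$ and $D\Phi(0)=\frac12\nabla^*\nabla+1$. Lemma
\ref{ift} gives a solution $u=o(1)$. Put $\theta=\theta_u$, and let $g'$ be the
hermitian metric with fundamental form $\omega'=\theta^{1,1}$. Its volume form
is $e^u\vol_{\hat g}$, so its Chern--Ricci form is exactly $-\theta$.

Put $\SN=\sum_{j\leq3}|\nabla^jN|$. The identity $d^2=0$ on $(d,0)$-forms shows
that $\theta^{0,2}$ is linear in $N$ and $\nabla N$, with bounded
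coefficients. The torsion of the Chern connection of $g'$ is linear in $N$ and
in $d\omega'=-d(\theta^{2,0}+\theta^{0,2})$. So the torsion and its first
derivative are $O(\SN)$, and the Chern curvature $R'$ is
$\Rm(g')+O(\SN)$. Now $R'$ commutes with $J'$, and $\Rm(g')$ has the riemannian
symmetries. Hence $R'$ is at distance $O(\SN)$ from the space of algebraic
K\"ahler curvature tensors. Its Ricci form is $-\omega'+O(\SN)$, and so
$$
R'=R_0+B+O(\SN),
$$
where $B$ is a K\"ahler curvature tensor with zero Ricci contraction. Also
$|B|-b_k$ tends uniformly to zero.

We now use the connection of \cite{Si88} on $T^{1,0}\oplus\C$. Let $\phi$ be
the identity, seen as a $(1,0)$-form with values in $\Hom(\C,T^{1,0})$. Add to
the Chern connection the constant multiple of $\phi+\phi^*$ which makes it
projectively flat on the ball. The off-diagonal part of the curvature is given
by the torsion, so the trace-free curvature is $F=(B\oplus0)+O(\SN)$. The class
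$2(d+1)c_2-dc_1^2$ is represented by $\frac{d+1}{4\pi^2}\tr(F\wedge F)$. As $B$
is a primitive $(1,1)$-form with skew-hermitian values,
$\tr(B\wedge B)\wedge\omega'^{\,d-2}$ is a fixed positive multiple of
$|B|^2\vol_{g'}$. The remaining terms of $\tr(F\wedge F)\wedge\theta^{d-2}$ are
$O(|B|\SN+\SN^2)$. By Proposition \ref{key6} we obtain
$$
\big(2(d+1)c_2-dc_1^2\big)(-c_1)^{d-2}\geq2c\int|B|^2-C\int\SN^2
\geq c\int|B|^2+\Big(\frac{ca^2}{4}-\e_k\Big)v_k .
$$
This is non-negative for $k$ large. If it vanishes then $B=0$ and $v_k=0$, so
$N=0$. Then $\omega'=\theta$ is a K\"ahler form with curvature $R_0$. Since
$\omega_k$ tames $J'$, we conclude as before.
\hfill $\Box$

\subsection{Correction of the metric in dimension four}
We use Koiso's estimate \cite{Ko78} and the Bianchi gauge, as in \cite{Bi00}.
The conventions are those of \cite{Be87}.

\medskip
{\bf Proof of Proposition \ref{key4}.}
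For a symmetric $2$-tensor $\alpha$ put $g'=\hat g_k+\alpha$ and
$\xi=\delta\alpha+\frac12d\tr\alpha$, the last expression being computed with
$\hat g_k$. For a large constant $A$ define
$$
\Phi_k(\alpha)=\Ric(g')+g'+\delta^*_{g'}\xi+A\chi_k\alpha .
$$
Then $\Phi_k(0)=o(1)$, and the linearization at zero is
$P_k=\frac12\Delta_L+1+A\chi_k$, where $\Delta_L$ is the Lichnerowicz
laplacian. We have
\begin{align*}
\la\Delta_L\alpha,\alpha\ra&=\int|\nabla\alpha|^2
+2\la\Ric\circ\alpha,\alpha\ra-2\la\mathring R\alpha,\alpha\ra,\\
0\leq\|d^\nabla\alpha\|^2+\|\delta\alpha\|^2&=\int|\nabla\alpha|^2
+\la\Ric\circ\alpha,\alpha\ra-\la\mathring R\alpha,\alpha\ra .
\end{align*}
Diagonalize $\alpha$ at a point, with eigenvalues $\lambda_i$, and let $K_{ij}$
be the sectional curvatures of the coordinate planes. Then
$\la\Ric\circ\alpha+\mathring R\alpha,\alpha\ra
=\sum_{i<j}K_{ij}(\lambda_i+\lambda_j)^2$. Using $\Ric+\hat g_k=o(1)$ we get
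$$
\la P_k\alpha,\alpha\ra\geq\int\Big(-\frac12\sum_{i<j}K_{ij}
(\lambda_i+\lambda_j)^2+(A\chi_k-\e_k)|\alpha|^2\Big).
$$
The sectional curvatures of $R_0$ lie in $[-\frac23,-\frac16]$. Choose $a$ so
that $K_{ij}\leq-\frac1{12}$ where $b_k\leq2a$. There the first term is at least
$\frac1{12}|\alpha|^2$, because
$\sum_{i<j}(\lambda_i+\lambda_j)^2\geq2|\alpha|^2$. Elsewhere $\chi_k=1$ and the
curvature is bounded. So for a fixed large $A$ we have $P_k\geq\frac1{20}$, and
Lemma \ref{ift} gives a solution $\alpha=o(1)$.

{}From here on we compute with $g'$. Put $S=\Ric(g')+g'$ and
$T=A\chi_k\alpha$, so that $S=-\delta^*\xi-T$. By the Bianchi identity
$S-\frac12(\tr S)g'$ is divergence free, hence $L^2$-orthogonal to
$\delta^*\xi$. This reads
$$
\int|\delta^*\xi|^2-\frac12(\delta\xi)^2
=-\int\Big\la T-\frac12(\tr T)g',\delta^*\xi\Big\ra .
$$
The left hand side equals $\frac12\int|\nabla\xi|^2-\Ric(\xi,\xi)$, and
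$\Ric(g')<0$. The right hand side is at most $\|T\|\,\|\nabla\xi\|$. So
$\|\nabla\xi\|\leq2\|T\|$ and $\|S\|\leq3\|T\|$. Now apply \eqref{support}.
\hfill $\Box$

\subsection{Correction of the almost complex structure in higher dimensions}
The coercivity used here is the one behind the vanishing theorem of Calabi and
Vesentini \cite{CV60}.

\medskip
{\bf Proof of Proposition \ref{key6}.}
Let $\Omega^q$ be the space of $(0,q)$-forms with values in $T^{1,0}$ for
$J_k$. We define $\bbd$ and $\bbd^*$ by the Chern connection of $\hat g_k$. The
Bochner--Kodaira--Nakano identity
$\Delta_{\bbd}=\Delta_{\bd}+[i\Theta,\Lambda]$ holds up to a first order
operator with coefficients $o(1)$. For the tensor $R_0$, the curvature term on
$\Omega^q$ is
$$
\frac{d+1-q-\Sigma}{d+1}.
$$
Here we identify $T^{1,0}$ with $\Lambda^{0,1}$, and $\Sigma$ is the sum of the
$q$ transpositions of the vector index with a form index. Its eigenvalues
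belong to $\{1,-q\}$, so the term is at least $(d-q)/(d+1)$. This is positive
for $q\leq2$, because $d\geq3$. Choose $a$ so that the curvature term stays
uniformly positive where $b_k\leq2a$. Together with G\aa rding's inequality,
this gives for a fixed large $A$
\begin{equation} \label{coercive}
\|\bbd\alpha\|^2+\|\bbd^*\alpha\|^2+A\int\chi_k|\alpha|^2
\geq c\|\alpha\|^2_{H^1},\qquad\alpha\in\Omega^q,\quad q=0,1,2 .
\end{equation}

A small $\mu\in\Omega^1$ defines an almost complex structure $J_\mu$ whose
$(0,1)$-space is the graph of $\mu$. We represent its Nijenhuis tensor by
$N(\mu)\in\Omega^2$, where $N(\mu)(V,W)$ is the projection of
$[V+\mu V,W+\mu W]$ to $T^{1,0}$ along the graph. On the limits
$N(\mu)=\bbd\mu+\frac12[\mu,\mu]$. By \eqref{coercive} with $q=1$ and Lemma
\ref{ift}, the equation
$$
\bbd^*N(\mu)+\bbd\bbd^*\mu+A\chi_k\mu=0
$$
has a solution $\mu=o(1)$. We take $J'_k=J_\mu$.

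Put $N=N(\mu)$, $\xi=\bbd^*\mu$ and $T=A\chi_k\mu$. The Jacobi identity says
that the Nijenhuis tensor of any almost complex structure is closed for the
$\bbd$-operator of that structure. So
\begin{equation} \label{system}
D_\mu N=0,\qquad\bbd^*N+\bbd\xi=-T,
\end{equation}
where $D_\mu$ is a linear first order operator and $D_\mu-\bbd$ has
coefficients $o(1)$. The first equation gives
$\|\bbd N\|\leq\e_k\|N\|_{H^1}$. The operator $\bbd^2$ is of first order with
coefficients $o(1)$, so
$|\la\bbd^*N,\bbd\xi\ra|\leq\e_k\|N\|\,\|\xi\|_{H^1}$. The second equation then
gives
$$
\|\bbd^*N\|^2+\|\bbd\xi\|^2\leq\|T\|^2+\e_k\|N\|\,\|\xi\|_{H^1}.
$$
We apply \eqref{coercive} to $N$ and to $\xi$ and absorb the small terms:
$$
\|N\|^2_{H^1}+\|\xi\|^2_{H^1}\leq C\Big(\|T\|^2
+\int\chi_k(|N|^2+|\xi|^2)\Big)\leq\e_kv_k,
$$
by \eqref{support}. Finally the system \eqref{system} in $(N,\xi)$ has
uniformly injective symbol. Summing the interior estimates over a cover of
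bounded multiplicity we get
$\|N\|_{H^3}\leq C(\|T\|_{H^2}+\|N\|+\|\xi\|)$, and \eqref{support} finishes the
proof.
\hfill $\Box$

\section{The Barth--Larsen theorem} \label{sect_barth}

In this Section $Z_k\subset M$ is as in Theorem \ref{barth}, all lengths refer
to $g_k$, and $m=2d-n+1$. We may suppose that $m\geq1$. Observe that $m\leq d$.

\subsection{A modified energy on the space of paths}
For $x\in Z_k$ and $v\in T_xM$, let $v^\perp$ be the normal component of $v$.
Let $B_x(v)$ be the square of the $h_k$-dual norm of the conormal covector
$g_k(v^\perp,\cdot)$. This is a bounded sequence of non-negative quadratic
forms. For a small $\e>0$ put
$$
H_x(v)=|v|^2-\e B_x(v).
$$
Let $\SP_k$ be the space of triples $(x,v,\gamma)$ with $x\in Z_k$,
$H_x(v)<1$, and $\gamma:[0,1]\to M$ a piecewise smooth path from $\exp_xv$ to a
point of $Z_k$. With $\beta(s)=s/(1-s)$ we define
$$
F(x,v,\gamma)=\beta(H_x(v))+\frac12\int_0^1|\dot\gamma|^2 .
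$$
The zero set of $F$ is a copy of $Z_k$. The rest of the Section is devoted to
the following

\begin{proposition} \label{index}
If $\e$ is small enough and $k$ is large enough depending on $\e$, every
critical point of $F$ with $F>0$ has index at least $m$.
\end{proposition}

{\bf Proof of Theorem \ref{barth}.}
Replacing $\gamma$ by a broken geodesic, as in \cite[\S16]{Mi63}, each set
$\{F<c\}$ retracts to a finite dimensional manifold. On it $F$ is a smooth
proper map to $[0,c)$, with the same critical points and indices. Lemma 22.5
of \cite{Mi63} says that if the minimum set of such a function is a manifold,
and all the other critical points have index at least $m$, then the space is
$(m-1)$-connected relative to the minimum set. No non-degeneracy is required.
So $(\SP_k,Z_k)$ is $(m-1)$-connected.

Shrinking $v$ to zero and adding the corresponding segment to $\gamma$, we see
that $\SP_k$ is homotopy equivalent, relative to $Z_k$, to the space of paths
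in $M$ with both ends on $Z_k$. A map $(D^j,\bd D^j)\to(M,Z_k)$ is a family of
such paths parametrized by $D^{j-1}$, and over $\bd D^{j-1}$ the paths lie in
$Z_k$ and can be made constant. For $1\leq j\leq m$ the family deforms to
constant paths, which compresses the map into $Z_k$.
\hfill $\Box$

\subsection{Two lemmas on hermitian forms}
A real quadratic form $q$ on a hermitian space is written uniquely as
$q=\SL+\re Q$, with $\SL$ hermitian and $Q$ complex symmetric. We put
$Q\xi=Q(\xi,\cdot)$. For the hessian of a function $f$ on a K\"ahler manifold
the hermitian part is the Levi form, denoted by $\SL f$.

\begin{lemma} \label{linear}
Let $\lambda>0$ verify $\lambda|\SL|\leq1$. If $\SL(\xi)-\lambda|Q\xi|^2$ is
negative definite on a complex subspace $\SV$, then $q$ has index at least
$\dim_\C\SV$.
\end{lemma}

{\bf Proof.}
Define an antilinear map $S$ by $Q(\xi,\eta)=\la\eta,S\xi\ra$, and put
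$q'(\xi)=q(\xi-\lambda S\xi)$. Expanding, and cancelling the terms which change
sign when $\xi$ is replaced by $i\xi$, we get
$$
\frac12\big(q'(\xi)+q'(i\xi)\big)=\SL(\xi)-2\lambda|S\xi|^2+\lambda^2\SL(S\xi)
\leq\SL(\xi)-\lambda|Q\xi|^2 .
$$
So a real subspace of $\SV$ on which $q'\geq0$ contains no complex line, and
has real dimension at most $\dim_\C\SV$. Hence $q'$ has index at least
$\dim_\C\SV$. As $q'$ is a pull-back of $q$, so does $q$.
\hfill $\Box$

\medskip
Let $X\subset\C^n$ be a limit, with second fundamental form $\II$ and limit
forms $B_x$. For a unit normal vector $u$ at $x$ put
$Q_u(V,V')=\la\II(V,V'),u\ra$. We also regard $u$ as a constant vector, so that
$B(u):x'\mapsto B_{x'}(u)$ is a function on $X$.

\begin{lemma} \label{levi}
There are $c_1,C_1>0$, independent of $X$, $x$ and $u$, such that
$$
\SL B(u)(V)\geq c_1|V|^2-C_1|Q_uV|^2,\qquad V\in T_xX .
$$
\end{lemma}

{\bf Proof.}
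Identifying $u$ with $\nu=\la\cdot,u\ra$, we see $B$ as a function on
$X\times(\C^n)^*$. On the conormal bundle it is the dual metric $h^*$. Choose a
local holomorphic conormal section $\sigma$ with $\sigma(x)=\nu$ and with
$d\sigma(V)$ orthogonal to $N_x^*$. Differentiating $\sigma|_{TX}=0$ gives
$|d\sigma(V)|=|Q_uV|$. As $h^*$ is uniformly Griffiths negative,
$$
c|V|^2\leq\SL(h^*(\sigma))(V)=\SL B(V,d\sigma(V))
\leq\SL B(V,0)+C|V||Q_uV|+C|Q_uV|^2 .
$$
The result follows from $C|V||Q_uV|\leq\frac c2|V|^2+C'|Q_uV|^2$.
\hfill $\Box$

\subsection{The index in the euclidean model}
Put $t_0=r_0/10$. For a limit $X$ and $t\in[t_0,1]$ we consider the ellipsoids
$E_x=\{v\in\C^n\,|\,H_x(v)\leq t^2\}$ and the function
$$
G(x,y)=\dist(y-x,E_x),\qquad x\in X,\ y\in\C^n,
$$
which is smooth where it is positive.

\begin{proposition} \label{flat}
For $\e$ small enough, independently of $X$ and $t$:
\begin{enumerate}
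\item Every critical point of $G$ on $X\times X$ with $G>0$ has index at least $m$.
\item For fixed $y\in\C^n$, every critical point of $G(\cdot,y)$ on $X$ with
$G\geq\e^{-2}$ has index at least $d$.
\end{enumerate}
\end{proposition}

{\bf Proof.}
Put $w=y-x$ and $e=w/|w|$. If $G>0$ then $|w|>t\geq t_0$. In terms of the
support function of $E_x$,
$$
G=\max_{|u|=1}\Big(\re\la w,u\ra-t\,\la(1-\e B_x)^{-1}u,u\ra^{1/2}\Big).
$$
After adding $t$ and dividing by $|w|$, the function being maximized is an
$O(\e/|w|)$ perturbation of $\re\la e,u\ra$. The latter has a unique maximum,
which is non-degenerate. So
\begin{equation} \label{expansion}
G=|w|-t-\frac{\e t}2B_x(e)+O(\e^2),
\end{equation}
where the remainder is estimated in $C^2$ as a function of $(x,w)$, uniformly
for $|w|\geq t_0$.

Let $(x,y)$ be a critical point on $X\times X$. By \eqref{expansion}, the
projections of $e$ to $T_xX$ and to $T_yX$ are $O(\e)$. Let $u=e+O(\e)$ be a
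unit normal at $x$. Write the hessian of $G$ as $\SL+\re Q$. It is uniformly
bounded, so we can fix $\lambda>0$ independent of $\e$ with
$\lambda|\SL|\leq1$. On $\xi=(V,W)$ the hessian of $|w|$ is
\begin{equation} \label{hess}
\frac{|W-V|^2-(\re\la W-V,e\ra)^2}{|w|}+\re\la\II_y(W,W)-\II_x(V,V),e\ra,
\end{equation}
and the second summand has no hermitian part. Consider
$$
\SV=\{(V,W)\in T_xX\oplus T_yX\ |\ W-V\in\C e\}.
$$
Its complex dimension is at least $2d-(n-1)=m$. For $\xi\in\SV$ we have
$|W-V|=|\la W-V,e\ra|=O(\e)|\xi|$, and so $|\xi|\leq2|V|$.

On $\SV$ the Levi form of $|w|$ is therefore $O(\e^2)$. The map
$(x,y)\mapsto(x,w)$ is holomorphic and sends $\xi$ to $(V,O(\e)|V|)$. So the
Levi form of $B_x(e)$ on $\xi$ is $\SL B(u)(V)+O(\e)|V|^2$. By
\eqref{expansion} and Lemma \ref{levi},
$$
\SL(\xi)\leq-\frac{\e t}2\big(c_1|V|^2-C_1|Q_uV|^2\big)+O(\e^2)|V|^2 .
$$
Pairing $\xi$ with the vectors $(V',0)$ and using \eqref{hess} we obtain
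$|Q_uV|\leq|Q\xi|+O(\e)|V|$. Hence
$$
\SL(\xi)-\lambda|Q\xi|^2\leq\Big(-\frac{\e t_0c_1}2+O(\e^2)\Big)|V|^2
+(\e C_1-\lambda)|Q\xi|^2 .
$$
For $\e$ small this is negative definite on $\SV$, and Lemma \ref{linear}
proves the first statement.

For the second one we have $|w|\geq\e^{-2}$. With $W=0$, the first summand of
\eqref{hess} is $O(\e^2)|V|^2$ for every $V$, and the derivatives of $e$ are
$O(\e^2)$. Criticality in $x$ again gives $e=u+O(\e)$. So the same inequalities
hold on $\SV=T_xX$.
\hfill $\Box$

\subsection{Proof of Proposition \ref{index}}
Fix $\e$ small enough for Proposition \ref{flat}. Let $(x,v,\gamma)$ be a
critical point with $F>0$, and put $t^2=H_x(v)$. Then $\gamma$ is a geodesic, of
some length $\ell$, normal to $Z_k$ at $y=\gamma(1)$. Varying $v$ we get
\begin{equation} \label{crit}
(d\exp_x)_v^*\,\dot\gamma(0)=2\beta'(t^2)\,(1-\e B_x)v .
\end{equation}
On balls of fixed radius $g_k$ converges to the euclidean metric. So for $k$
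large \eqref{crit} gives $\ell\geq t>0$. It also shows that, in normal
coordinates at $x$, the angle between $\dot\gamma(0)$ and $v$ is $O(\e)$ up to
an error tending to zero.

We claim that $t\geq t_0$. Otherwise $|v|\leq2t_0$ and $\ell\leq3t_0$. Then
$0<\dist(x,y)\leq r_0/2$, and the direction from $y$ to $x$ makes an angle less
than $\pi/6$ with the normal vector $-\dot\gamma(1)$. So $x$ lies in the open
ball of radius $r_0/2$ tangent to $Z_k$ at $y$ in that direction. This ball
does not meet $Z_k$, by condition 2 of Definition \ref{def:ah}, and the claim
follows.

Suppose now that for infinitely many $k$ there is a critical point
$(x_k,v_k,\gamma_k)$ with $F>0$ and index less than $m$. Along a subsequence,
$(Z_k,x_k)$ converges to a limit $X$, the vectors $v_k$ converge, and
$t_k\to t\in[t_0,1]$. Put $R=\e^{-2}$ and
$\Sigma_k=\{(x,v)\,|\,H_x(v)=t_k^2\}$. We may assume that we are always in one
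of two cases.

If $\ell_k\leq R$, we vary $(x,v,y)$ in $\Sigma_k\times Z_k$ and join $\exp_xv$
to $y$ by the minimal geodesic. On this family $F$ is a constant plus
$\frac12D_k^2$, where $D_k=\dist(\exp_xv,y)$.

If $\ell_k>R$, let $y_k$ be the point of $\gamma_k$ at arc length $R$. We keep
$\gamma_k$ fixed from $y_k$ on, vary $(x,v)$ in $\Sigma_k$, and join $\exp_xv$
to $y_k$ by the minimal geodesic. On this family $F$ is a constant plus
$\frac{\ell_k}{2R}D_k^2$, where $D_k=\dist(\exp_xv,y_k)$.

In both cases $D_k$ has a critical point of index less than $m$, with critical
value in $[t_0,R]$. Along a subsequence these points converge, and near them
$D_k$ converges smoothly to $D=|y-x-v|$. The limit point is critical for $D$. Its
index is less than $m$, because negative definite subspaces persist under small
perturbations.

By \eqref{crit}, at the limit point $y-x-v$ is an outward normal to $E_x$ at
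$v$. So $v$ is the point of $E_x$ nearest to $y-x$. Restricting $D$ to the graph
of the nearest point map we get the function $G$, on $X\times X$ in the first
case and on $X$ in the second. Thus $G$ has a critical point of index less than
$m$, with $G\geq t_0$ in the first case and $G=\e^{-2}$ in the second. This
contradicts Proposition \ref{flat}.
\hfill $\Box$

\section{Applications to determinantal submanifolds} \label{determinantal}

\subsection{The known constructions}
Suppose that $[\omega/2\pi]=c_1(L)$, and let $E,F$ be hermitian bundles with
connections. Asymptotically holomorphic sections are taken in the usual sense:
they are bounded, and their $\bbd$ is $O(k^{-1/2})$ with all its derivatives.

\begin{proposition} \label{examples}
The following sequences are uniformly asymptotically holomorphic with positive
normal bundle.
\begin{enumerate}
\item The zero sets of uniformly transverse asymptotically holomorphic sections
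of $E\ox L^{\ox k}$.
\item The rank $r$ loci of asymptotically holomorphic sections $\varphi_k$ of
$\Hom(E,F)\ox L^{\ox2k}$ which are uniformly transverse to the matrices of rank
$r$ and stay at a fixed distance from those of lower rank.
\end{enumerate}
\end{proposition}

{\bf Proof.}
On a ball of fixed $g_k$-radius around any of its points, $Z_k$ is defined by
bounded asymptotically holomorphic equations whose differential has a uniformly
bounded right inverse. The implicit function theorem gives the three conditions
of Definition \ref{def:ah}.

In a radial gauge $L^{\ox k}$ converges to the holomorphic line bundle
$L_\infty$ over $\C^n$ whose curvature is the standard K\"ahler form. The
bundles $E$ and $F$ become flat, and the sections converge to holomorphic ones.
In the first case $N_X$ is holomorphically isomorphic to a sum of copies of
$L_\infty|_X$. In the second one
$N_X\cong\Hom(\ker\varphi,\operatorname{coker}\varphi)$ is a holomorphic
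quotient of a sum of copies of $L_\infty^{\ox2}|_X$. Let $h_k$ be the metric
induced in this way by the derivative of the section. Griffiths curvature does
not decrease in quotients, so Definition \ref{def:pos} holds.
\hfill $\Box$

\begin{remark}
By the Lefschetz theorem of \cite{Au97}, a $4$-dimensional zero set as in
{\rm (1)} has the fundamental group of $M$. By \cite{Go95} this can be any
finitely presented group. So the manifolds of Theorem \ref{my0} are in general
not homotopy equivalent to K\"ahler manifolds.
\end{remark}

\subsection{Complex codimension two}
One motivation of \cite{MPS} was to find submanifolds which are not zero sets.
In complex codimension two this cannot be done in high dimensions.

\begin{corollary}
Let $Z_k$ be uniformly asymptotically holomorphic with positive normal bundle,
with $d=n-2$ and $n\geq6$. For $k$ large, $Z_k$ is the transverse zero set of a
smooth section of a complex rank two bundle over $M$.
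\end{corollary}

{\bf Proof.}
The pair $(M,Z_k)$ is $3$-connected by Theorem \ref{barth}. So
$H^2(M;\mathbb Z)\to H^2(Z_k;\mathbb Z)$ is an isomorphism, and the determinant
of the normal bundle $N$ extends to a line bundle $A$ over $M$. We now make the
smooth version of Serre's construction. Let $\pi:U\to Z_k$ be a tubular
neighborhood and $s$ the tautological section of $\pi^*N$. Over $U-Z_k$ it gives
an isomorphism $\pi^*N\cong\C\oplus A$ sending $s$ to $(1,0)$. Gluing $\pi^*N$ to
$(\C\oplus A)|_{M-Z_k}$ we obtain the bundle and the section.
\hfill $\Box$

\subsection{Sharpness of the range}
Take $c\geq2$ and $M=\CP^{2c+1}$. Let $Z_k$ be the rank one locus of a morphism
$\C^2\ox(L^*)^{\ox k}\to\C^{c+1}\ox L^{\ox k}$ given by the construction of
\cite[Theorem 1.6]{MPS}. The rank zero locus has expected complex codimension
$2c+2$, so it is uniformly avoided and Proposition \ref{examples} applies. Here
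$d=c+1$, and Theorem \ref{barth} says that $(M,Z_k)$ is $2$-connected.

The kernel of the morphism identifies $Z_k$ with a transverse zero set of
$\mathcal O(2k,1)^{\oplus(c+1)}$ in $\CP^{2c+1}\times\CP^1$. Let $x,y$ be the
restrictions to $Z_k$ of the hyperplane classes of the two factors. Then
$$
y^2=0,\qquad\la x^cy,[Z_k]\ra=(2k)^{c+1},\qquad
\la x^{c+1},[Z_k]\ra=(c+1)(2k)^c .
$$
So $y\neq0$ and $x^2\neq0$ rationally, while $y^2=0$. Hence $x$ and $y$ are
linearly independent and $b_2(Z_k)\geq2$. The pair $(M,Z_k)$ is therefore not
$3$-connected.

\begin{remark}
Proposition 5.5 in the February 2000 version of \cite{MPS} states that a
determinantal submanifold with only one stratum has the homology of $M$ in
degrees less than $d$. The example above, where $d\geq3$, shows that this range
is too large. The extra class comes from the kernel bundle, as is well known in
the algebraic case \cite{De00}. Theorem \ref{barth} gives a valid range for all
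these submanifolds.
\end{remark}

\end{document}
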